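\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ux}{\underline{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\title[The instanton formula for mean field bosons]{The one-loop instanton formula for a system of mean field bosons}
\author{Claude}
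\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons on a torus with a smooth mean field interaction, in the case where the Hartree functional has two minimizers exchanged by a symmetry. Assuming that the minimizers are nondegenerate and that the instanton joining them is unique and nondegenerate, we prove that the two lowest eigenvalues differ by $(A+o(1))\sqrt N e^{-NS}$. Here $S$ is the action of the instanton, which solves the imaginary time Hartree system, and $A>0$ is an explicit one-loop factor to which all of the infinitely many modes of the condensate contribute. The proof rests on pointwise WKB asymptotics for the eigenfunctions in terms of the empirical measure. We verify the assumptions for the model of atoms self-organizing in an optical cavity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main discussion}
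The minimizer of the Hartree functional of a Bose gas may break a symmetry of the system \cite{AFGST}. The many-body ground state, being unique, cannot do so. One expects instead that the two lowest eigenstates are the even and odd superpositions of two condensates, and that the whole gas tunnels from one condensate to the other at a rate given by the difference of the eigenvalues.

We study this effect for the Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N\bigl(-\Delta_{x_j}+V(x_j)\bigr)+\frac1{2N}\sum_{j,k=1}^N w(x_j,x_k)
\end{equation}
on $L^2_{sym}((\T^d)^N)$, where $\T=\R/2\pi\mathbb Z$, $d\geq1$, and $V$ and $w(x,y)=w(y,x)$ are smooth and real. No sign or smallness condition is imposed. If $w$ depends on $x-y$ only, the terms $j=k$ merely add a constant. We write $E_0<E_1\leq\cdots$ for the eigenvalues.

The low-lying spectrum of mean field bosons is described by Bogoliubov theory \cite{LNSS}, and to all orders in $1/N$ for a unique condensate \cite{BPS}. For several nondegenerate condensates, Nam and Seiringer \cite{NS} showed that the limiting spectrum is the union of the Bogoliubov spectra. For two symmetric condensates, this says that $E_1-E_0\to0$. The formal instanton calculus \cite{Coleman}, with $1/N$ in the role of Planck's constant, predicts much more.

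\begin{ques}\label{q:split}
Is $E_1-E_0$ asymptotic to $A\sqrt Ne^{-NS}$, where $S$ is the action of an instanton and $A$ is determined by the fluctuations about it?
\end{ques}

For double wells in a fixed finite dimension, the corresponding question was settled by Harrell \cite{Harrell}, Simon \cite{Simon}, and Helffer and Sj\"ostrand \cite{HS}; see \cite{JMS,Shapiro} for probabilistic approaches. Models with two one-particle modes reduce to a finite-dimensional semiclassical problem (see e.g.\ \cite{BS}), but \eqref{eq:HN} does not. In the physics literature, macroscopic tunneling of a condensate has been treated by collective coordinates \cite{Stoof,KYT} and by numerical solution of the instanton equations \cite{FA,MWHCMW}. As pointed out in \cite{MWHCMW}, a collective coordinate misses the determinant of the remaining modes.

Rigorous results with infinitely many degrees of freedom are few. Aida \cite{Aida} proved an exponential upper bound on the splitting for $P(\phi)_2$ Hamiltonians. Brooks and Di Ges\`u \cite{BDG} obtained sharp asymptotics for the stochastic Allen--Cahn generator, whose ground state is explicit. The work \cite{ORS} on bosons in a double well concerns a different regime, in which the condensate is unique and the wells move apart. We do not know of an earlier proof of the asymptotics in Question~\ref{q:split} for a Bose gas with an infinite-dimensional one-particle space. Theorem~\ref{thm:split} below gives one, under the counterparts of the usual finite-dimensional nondegeneracy assumptions.

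The main obstacle is that the splitting is decided by configurations on which the eigenfunctions are exponentially small, and which norm approximations do not see. This leads to a second question.

\begin{ques}\label{q:WKB}
Can the eigenfunctions be determined up to a factor $1+o(1)$, uniformly over configurations at a macroscopic distance from the condensate?
\end{ques}

Theorem~\ref{thm:WKB} shows that they can.

\section{Statement of main results and blueprint of proofs}
\subsection{The instanton}
We normalize Lebesgue measure on $\T^d$ to have mass one. Let $\PP$ be the space of probability measures on $\T^d$ with the weak topology. We identify measures with their densities and write $(w\mu)(x)=\int w(x,y)d\mu(y)$. Set
\[
\W(\mu)=\ip V\mu+\tfrac12\ip{w\mu}\mu,\qquad \E(\mu)=\int|\nabla\sqrt\mu|^2+\W(\mu),\qquad e=\min_\PP\E.
\]
Thus $\E$ is the Hartree functional, and $H_N=-\Delta+N\W(\mu_{\ux})$, where $\mu_{\ux}=\frac1N\sum_j\delta_{x_j}$. Let $R$ be an isometric involution of $\T^d$ which preserves $V$ and $w$. It acts on functions, measures, and configurations.

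\medskip\noindent\textbf{(H1)} \emph{$\E$ has exactly two minimizers $\rho_\pm=\phi_\pm^2$, with $\rho_-=R\rho_+$, and
\[
\ip\eta{h_+\eta}+2\ip{\phi_+\eta}{w(\phi_+\eta)}>0\qquad\text{for all real } \eta\in H^1\setminus\{0\} \text{ with }\eta\perp\phi_+.
\]}%
Here $h[\mu]=-\Delta+V+w\mu-e-\frac12\ip{w\rho_+}{\rho_+}$ and $h_+=h[\rho_+]$. The functions $\phi_\pm$ are smooth and positive, and $h_+\geq0$ has kernel $\R\phi_+$.

\medskip
The action of a curve $m$ in $\PP$ is
\[
\A_{[a,b]}[m]=\int_a^b\Bigl(\tfrac14|\dot m_t|^2+\E(m_t)-e\Bigr)dt,
\]
where $|\dot m_t|$ is the speed in the quadratic Wasserstein metric \cite{AGS}. We omit the subscript when the interval is the whole domain of $m$. Let $S$ be the infimum of $\A[m]$ over curves $m:\R\to\PP$ with $m_{\pm\infty}=\rho_\pm$. A minimizer is called an \emph{instanton}.

\begin{prop}\label{prop:inst}
Assume \textup{(H1)}. Then $0<S<\infty$ and an instanton exists. Every instanton has the form $\rho_t=u_tv_t$, where $u,v$ are smooth positive solutions of
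\begin{equation}\label{eq:sys}
\partial_tu=h[uv]u,\qquad \partial_tv=-h[uv]v,
\end{equation}
which converge exponentially in every $C^k$ to positive multiples of $\phi_\pm$ as $t\to\pm\infty$.
\end{prop}

The system \eqref{eq:sys} is the Hartree equation in imaginary time, with the field and its conjugate treated as independent unknowns, as in \cite{FA}. In terms of the variations $n$ of $\rho$ and $\theta$ of $\log u$, its linearization is
\begin{gather}
\partial_tn=\Delta n-2\dv\bigl(n\nabla\log u+\sqrt\rho\,\xi\bigr),\qquad \textstyle\int n=0,\label{eq:lin1}\\
\xi=\sqrt\rho\,\nabla\theta,\qquad\partial_t\theta+\Delta\theta+2\nabla\log u\cdot\nabla\theta=wn.\label{eq:lin2}
\end{gather}
For arbitrary $\xi\in L^2(\R\times\T^d;\R^d)$, let $\sT\xi$ be the solution of \eqref{eq:lin1} which vanishes at $t=-\infty$. The second variation of the action is
\[
\Q(\xi)=2\|\xi\|_{L^2}^2+\int_\R\ip{\sT\xi}{w\sT\xi}dt.
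\]
Time translation produces the zero mode $\xi^0=\sqrt\rho\,\nabla\partial_t\log u$, for which $\sT\xi^0=\dot\rho$ and $\Q(\xi^0)=0$.

\medskip\noindent\textbf{(H2)} \emph{The instanton is unique up to time translation, and $\Q(\xi)>0$ for $\xi\notin\R\xi^0$.}

\medskip
Since $R\rho_{-t}$ is also an instanton, we can fix the origin of time so that $R\rho_{-t}=\rho_t$. Then $\rho_0\neq\rho_\pm$, and each half of the instanton has action $S/2$. We normalize $u_t\to\phi_+$ as $t\to+\infty$ and write $(u_\infty,\rho_\infty)=(\phi_+,\rho_+)$.

\subsection{Statement of main results}
By a \emph{Jacobi field} we mean an exponentially decaying solution $(n,\theta)$ of \eqref{eq:lin1}--\eqref{eq:lin2} on a half-line. We will see that for $\tau\geq0$, each smooth $n_\tau$ of mean zero extends to a unique Jacobi field on $[\tau,\infty)$, and that
\[
\theta_\tau=-Q_\tau n_\tau+\text{const}
\]
for an operator $Q_\tau$ with a smooth symmetric kernel. Define $Q_\infty$ in the same way from the stationary solution $u=v=\phi_+$. Let $\Pi_\rho$ denote the orthogonal projection onto $\{\sqrt\rho\}^\perp$ in $L^2(\T^d)$, and set
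\begin{gather*}
M_0=1+\Pi_{\rho_0}\sqrt{\rho_0}\,(Q_0+RQ_0R)\sqrt{\rho_0}\,\Pi_{\rho_0},\qquad
M_\infty=1+2\Pi_{\rho_+}\phi_+Q_\infty\phi_+\Pi_{\rho_+},\\
\gamma_\tau=\int(\nabla_x\cdot\nabla_yQ_\tau)(x,x)\rho_\tau(x)dx,\qquad z=\dot\rho_0/\sqrt{\rho_0}.
\end{gather*}
The operators $M_0-1$ and $M_\infty-1$ are trace class. By Lemma~\ref{lem:M} below, $M_\infty>0$, while $M_0\geq0$ has the one-dimensional kernel $\R z$. We write $\det'$ for the product of the nonzero eigenvalues.

\begin{thm}[Instanton formula]\label{thm:split}
Assume \textup{(H1)} and \textup{(H2)}. Then, as $N\to\infty$,
\[
E_1-E_0=(A+o(1))\sqrt N\,e^{-NS},
\]
where
\begin{equation}\label{eq:A}
A=\sqrt{\frac2\pi}\;\|z\|_{L^2}\Bigl(\frac{\det M_\infty}{\det'M_0}\Bigr)^{1/2}\exp\Bigl(-2\int_0^\infty(\gamma_t-\gamma_\infty)dt\Bigr)\in(0,\infty).
\end{equation}
\end{thm}

Let $\psi_0,\psi_1$ be real orthonormal eigenfunctions for $E_0,E_1$, each of definite parity under $R$.

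\begin{thm}[Pointwise WKB asymptotics]\label{thm:WKB}
Assume \textup{(H1)} and \textup{(H2)}, and let $F,F_1$ be the functions constructed in Section~\ref{sec:con}. For large $N$, $\psi_0$ is even and $\psi_1$ is odd. With a suitable choice of signs,
\[
\psi_j(\ux)=\bigl(2^{-1/2}+o(1)\bigr)(\det M_\infty)^{1/4}e^{-NF(\mu_{\ux})-F_1(\mu_{\ux})},\qquad j=0,1,
\]
uniformly for $\mu_{\ux}$ in a neighborhood of $\rho_+$ which does not depend on $N$.
\end{thm}

Consequently, the states $(\psi_0\pm\psi_1)/\sqrt2$ concentrate at $\rho_\pm$, and the Schr\"odinger evolution exchanges them after time $(\pi/A+o(1))N^{-1/2}e^{NS}$. Our last result verifies the assumptions for a standard model of atoms in an optical cavity (cf.\ \cite{NSD}).

\begin{thm}[The cavity model]\label{thm:cav}
Let $d=1$, $V=0$, $w(x,y)=-\kappa\cos x\cos y$, and $Rx=x+\pi$. Then \textup{(H1)} and \textup{(H2)} hold for all sufficiently large $\kappa$.
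\end{thm}

\begin{remark}
Formula \eqref{eq:A} expresses the one-loop factor through Jacobi fields, in the manner of Gelfand and Yaglom, and needs no regularization. We do not treat singular interactions or degenerate instantons.
\end{remark}

The proofs have three stages. First, we solve a Hamilton--Jacobi equation and a sequence of transport equations on the space of measures, near half of the instanton. This gives a positive function $\Psi_N$ which solves the eigenvalue equation to any order in $1/N$. That a value function is smooth near a unique stable minimizer is an idea we take from finite horizon mean field control \cite{CS,CJMS}.

Second, we compare an eigenfunction $\psi$ with $\Psi_N$. Large deviations, used as in \cite{Simon}, control $\psi/\Psi_N$ up to a factor $e^{o(N)}$. This ratio is almost harmonic for the diffusion with drift $2\nabla\log\Psi_N$ (cf.\ \cite{JMS}). The key point is that this diffusion, although it lives in dimension $dN$, satisfies a Doeblin bound with a constant which is only polynomially small in $N$. Taking enough terms in the expansion therefore forces the ratio to be constant.

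Third, as in \cite{HS}, we express the splitting as a flux through the middle of the instanton. The flux is computed by Laplace's method for empirical measures \cite{Bolthausen}.

\subsection{Organization of the paper}
Sections~\ref{sec:not} and~\ref{sec:pre} contain notation and the results which we quote. Sections~\ref{sec:con}, \ref{sec:cor}, and~\ref{sec:split} carry out the three stages. Theorem~\ref{thm:cav} is proved in Section~\ref{ssec:ex}.

\section{Notation}\label{sec:not}
Positive constants $c,C$ do not depend on $N$. Fix an integer $s_0>d/2+3$ and write $\|\cdot\|$ for the norm of $H^{-s_0}(\T^d)$, which metrizes the compact space $\PP$. Let $H_1^{-s}$ be the affine space of elements of $H^{-s}$ of mass one. The entropy is $\Ent\mu=\int\mu\log\mu\in[0,\infty]$. For $O\subset\PP$, ``on $O$'' also means on the set $\{\ux:\mu_{\ux}\in O\}$.

Let $\Gamma\subset\PP$ be compact. A function $F$ on a neighborhood of $\Gamma$ in $H_1^{-s_0}$ is \emph{smooth near $\Gamma$} if, for every $s\geq s_0$, it agrees near $\Gamma$ with a $C^\infty$ function on a neighborhood of $\Gamma$ in $H_1^{-s}$. Its derivatives are given by kernels $\delta F(\mu)(x)$ and $\delta^2F(\mu)(x,y)$, which are paired with distributions of mean zero. These kernels have any prescribed finite regularity once the neighborhood is small enough, and we shrink neighborhoods for this purpose without comment. The chain rule gives
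\begin{equation}\label{eq:chain}
\nabla_{x_j}F(\mu_{\ux})=N^{-1}\nabla\delta F(x_j),\qquad \Delta_{\ux}F(\mu_{\ux})=\ip{\Delta\delta F}{\mu_{\ux}}+N^{-1}\Lambda F(\mu_{\ux}),
\end{equation}
where $\Lambda F(\mu)=\int(\nabla_x\cdot\nabla_y\delta^2F)(x,x)d\mu(x)$. If $F,F'$ are smooth near $\Gamma$, then so are $\Lambda F$ and $\mu\mapsto\ip{\nabla\delta F\cdot\nabla\delta F'}\mu$.

\section{Preliminaries}\label{sec:pre}
\subsection{Curves of measures}
Define
\[
I_{[a,b]}[m]=\inf\Bigl\{\int_a^b\Bigl(\tfrac14\int|\alpha_t|^2dm_t+\W(m_t)-e\Bigr)dt:\ \partial_tm=\Delta m-\dv(\alpha m)\Bigr\}.
\]
The infimum is attained when it is finite. We use the following standard facts; for the first two, see \cite{AGS,DG,DLR}.

\begin{itemize}
\item[(P1)] $I_{[a,b]}$ and $\A_{[a,b]}$ have compact sublevel sets in $C([a,b];\PP)$.
\item[(P2)] $\Ent m_t\leq I_{[0,t]}[m]+C_t$ for $t>0$. If $\Ent m_a<\infty$, then
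\[
I_{[a,b]}[m]=\A_{[a,b]}[m]+\tfrac12\Ent m_b-\tfrac12\Ent m_a.
\]
\item[(P3)] $\Ent$ is lower semicontinuous. By Rellich's theorem, it is continuous on sublevel sets of $\E$.
\end{itemize}
Under (H1), $\E-e$ is bounded below by a positive constant outside any neighborhood of $\{\rho_\pm\}$. Since $\A[m]\geq\int\sqrt{\E(m_t)-e}\,|\dot m_t|dt$, we also have the following.
\begin{itemize}
\item[(P4)] A curve of finite action on a half-line converges to $\rho_+$ or $\rho_-$. If its action is small, then it stays uniformly close to its limit.
\end{itemize}
A curve of action at most $C$ has, in each unit interval, a time at which $\E-e\leq C$. We call this a \emph{good time}. For $m:[0,\infty)\to\PP$, set
\[
J[m]=I_{[0,t]}[m]-\tfrac12\Ent m_t+\A_{[t,\infty)}[m],
\]
with $J[m]=\infty$ if $I_{[0,t]}[m]=\infty$. By (P2), this is independent of $t>0$, and it equals $\A[m]-\frac12\Ent m_0$ if $\Ent m_0<\infty$.

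\subsection{Large deviations and Laplace's method}
Let $G_N,G:\PP\to(-\infty,\infty]$ be uniformly bounded below. Suppose that $G$ is lower semicontinuous and that $\liminf G_N(\mu_N)\geq G(\mu)$ whenever $\mu_N\to\mu$. Sanov's theorem and Varadhan's upper bound give, for closed $O\subset\PP$,
\begin{equation}\label{eq:Sanov}
\liminf_{N\to\infty}-\frac1N\log\int_{\mu_{\ux}\in O}e^{-NG_N(\mu_{\ux})}d\ux\geq\min_O\,(G+\Ent).
\end{equation}
Next, let $\mu_t^N$ be the empirical measure of $N$ independent Brownian motions with generator $\Delta$, with deterministic initial values $\mu_0^N\to\mu$. For $\Theta\in C(\PP)$, the large deviation principle of Dawson and G\"artner \cite{DG} gives in the same way
\begin{multline}\label{eq:DG}
\liminf_{N\to\infty}-\frac1N\log\mathbb E\exp\Bigl(-N\int_0^1(\W-e+\Theta)(\mu_t^N)dt-NG_N(\mu_1^N)\Bigr)\\
\geq\min_{m_0=\mu}\Bigl(I_{[0,1]}[m]+\int_0^1\Theta(m_t)dt+G(m_1)\Bigr).
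\end{multline}

\begin{lemma}[Bolthausen \cite{Bolthausen}]\label{lem:Lap}
Let $\rho$ be a smooth positive density and let $O$ be a closed neighborhood of $\rho$ in $\PP$. Let $U$ be $C^\infty$ on a neighborhood of $O$ in $H_1^{-s_0}$. Suppose that $\rho$ is the unique minimizer of $U+\Ent$ on $O$, and that $M=1+\Pi_\rho\sqrt\rho\,\delta^2U(\rho)\sqrt\rho\,\Pi_\rho>0$. Then for $a\in C(O)$,
\[
\int_{\mu_{\ux}\in O}a(\mu_{\ux})e^{-NU(\mu_{\ux})}d\ux=\bigl(a(\rho)(\det M)^{-1/2}+o(1)\bigr)e^{-N(U(\rho)+\Ent\rho)}.
\]
\end{lemma}

This is the theorem of \cite{Bolthausen} for the bounded random vectors $\delta_{x_j}$ in the Hilbert space $H^{-s_0}$. The restriction to $O$ and the factor $a$ are handled by \eqref{eq:Sanov}.

\section{The construction: defining the WKB state}\label{sec:con}
We treat two cases together. In the \emph{stationary case}, we assume only (H1) and take $(u_t,\rho_t)\equiv(\phi_+,\rho_+)$. We then write $\sT_\infty,\Q_\infty$ for $\sT,\Q$. In the \emph{instanton case}, we assume (H2) as well. In both, $\Gamma=\{\rho_\tau:0\leq\tau\leq\infty\}$. The proof of Proposition~\ref{prop:inst} uses the stationary case only, so the argument is not circular.

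\subsection{Step 1: The linearized problem}
\begin{lemma}\label{lem:coer}
We have $\Q_\infty(\xi)\geq c\|\xi\|_{L^2}^2$ for all $\xi$. In the instanton case, $\Q(\xi)\geq c\|\xi\|_{L^2}^2$ for all $\xi$ supported in $\{t\geq0\}$.
\end{lemma}

\begin{proof}
Let $P_{t,t'}$ be the propagator of \eqref{eq:lin1} with $\xi=0$. Its solutions satisfy
\[
\frac d{dt}\int\frac{n^2}\rho=-2\int\rho\,\Bigl|\nabla\frac n\rho\Bigr|^2\leq-c\int\frac{n^2}\rho.
\]
By parabolic smoothing, $P_{t,t'}$ has norm at most $Ce^{-c(t-t')}$ on the elements of $H^{-1}$ of mean zero. Hence
\begin{equation}\label{eq:T}
(\sT\xi)_t=-2\int_{-\infty}^tP_{t,t'}\dv(\sqrt{\rho_{t'}}\,\xi_{t'})dt'
\end{equation}
defines a bounded operator $L^2\to L^2(\R;H^{-1})$.

In the stationary case, write $\sT_\infty\xi=\phi_+\eta$. Then $\partial_t\eta+h_+\eta=-2\phi_+^{-1}\dv(\phi_+\xi)$. We pair this with $\eta$ and use $\ip\eta{h_+\eta}=\int\rho_+|\nabla(\eta/\phi_+)|^2$ to obtain $\int\ip\eta{h_+\eta}dt\leq4\|\xi\|_{L^2}^2$. Since $w$ is compact, (H1) implies
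\[
2\ip{\phi_+\eta}{w(\phi_+\eta)}\geq-(1-c)\ip\eta{h_+\eta}.
\]
Thus $\Q_\infty(\xi)\geq2c\|\xi\|_{L^2}^2$.

In the instanton case, Duhamel's formula shows that for $0\leq t'\leq t$, the kernel of $\sT-\sT_\infty$ has norm at most $C\min(e^{-c(t-t')},e^{-ct'})$ from $L^2$ to $H^{-1}$. This bound is square integrable, and the embedding $H^{-1}\subset H^{-s_0}$ is Hilbert--Schmidt. So $\Q-\Q_\infty$ is a compact form on the fields supported in $\{t\geq0\}$. The zero mode is not such a field, because $\rho_0\neq\rho_-$. By (H2), $\Q$ is therefore positive definite on this subspace. Being a compact perturbation of a coercive form, it is coercive.
\end{proof}

We also record that solutions of \eqref{eq:lin1}--\eqref{eq:lin2} satisfy
\begin{equation}\label{eq:Green}
\frac d{dt}\ip\theta n=2\int|\xi|^2dx+\ip n{wn}.
\end{equation}
If $(n,\theta)$ is a Jacobi field on $[\tau,\infty)$ with $\tau\geq0$ and $n_\tau=0$, then \eqref{eq:Green} gives $\Q(\xi1_{t\geq\tau})=0$. By Lemma~\ref{lem:coer}, such a field vanishes. So a Jacobi field is determined by $n_\tau$.

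\subsection{Step 2: The phase}
\begin{prop}\label{prop:F}
There are $\beta>0$, a function $F$ smooth near $\Gamma$, and a semiflow $\Phi_t$ defined near $\Gamma$ and preserving $\PP$, with the following properties.
\begin{itemize}
\item[(i)] For each $s\geq s_0$, the map $\mu\mapsto(e^{\beta t}(\Phi_t\mu-\rho_+))_{t\geq0}$ is $C^\infty$ from a neighborhood of $\Gamma$ in $H_1^{-s}$ to $C_b(\R_+;H^{-s})$. Moreover, $\Phi_t\rho_\tau=\rho_{\tau+t}$, and $m_t=\Phi_t\mu$ solves
\begin{equation}\label{eq:flow}
\partial_tm=\Delta m+2\dv(m\nabla\delta F(m)).
\end{equation}
\item[(ii)] $F(\rho_+)=-\frac12\Ent\rho_+$, and
\begin{equation}\label{eq:HJ}
\W(\mu)-e+\ip{\Delta\delta F-|\nabla\delta F|^2}\mu=0.
\end{equation}
\item[(iii)] $\delta F(\rho_\tau)=-\log u_\tau$ and $\delta^2F(\rho_\tau)=Q_\tau$ for $0\leq\tau\leq\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\beta$ be smaller than the spectral gap of $h_+$ and than the decay rate of $\rho_t-\rho_+$. Let $Y=e^{-\beta t}L^2(\R_+;H^s)$, which embeds in $L^1(\R_+;H^s)$. For $\sigma\in Y$ and $\mu\in H_1^{-s}$, define $\hat u,\hat v$ by the Volterra equations
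\[
\hat u_t=\phi_+-\int_t^\infty e^{-(t'-t)h_+}\sigma_{t'}\hat u_{t'}dt',\qquad
\hat v_t=e^{-th_+}\frac\mu{\hat u_0}-\int_0^te^{-(t-t')h_+}\sigma_{t'}\hat v_{t'}dt'.
\]
Then $\partial_t\hat u=(h_++\sigma)\hat u$ and $\partial_t\hat v=-(h_++\sigma)\hat v$. The Feynman--Kac formula gives $\hat u>0$, and $\hat v\geq0$ if $\mu\in\PP$. The product $m=\hat u\hat v$ has mass one and solves
\[
\partial_tm=\Delta m-2\dv(m\nabla\log\hat u),\qquad m_0=\mu.
\]
By Gronwall's inequality, $\hat u$ and $\hat v$ are bounded in $H^s$ and $H^{-s}$, respectively. By Young's inequality, $\hat u-\phi_+$ and the component of $\hat v$ orthogonal to $\phi_+$ belong to $e^{-\beta t}(L^2\cap C_b)$. So does $\ip{\phi_+}{\hat v}-1=\ip{\phi_+-\hat u}{\hat v}$, and hence so does $m-\rho_+$. These bounds persist under small complex perturbations of $(\sigma,\mu)$, so the dependence on $(\sigma,\mu)$ is analytic.

We wish to solve
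\begin{equation}\label{eq:fix}
\sigma-w(m-\rho_+)=0
\end{equation}
for $\sigma\in Y$. For $\mu=\rho_\tau$, one solution is $\sigma^\tau=w(\rho_{\tau+\cdot}-\rho_+)$. Consider a variation $\sigma'$ of $\sigma^\tau$. Then $\theta=\hat u'/\hat u$ solves \eqref{eq:lin2} with $\sigma'$ in place of $wn$, so that $\sqrt\rho\,\nabla\theta=-\frac12\sT_\tau^*\sigma'$. Here $\sT_\tau$ is the restriction of $\sT$ to $[\tau,\infty)$, shifted to $\R_+$. Therefore
\begin{equation}\label{eq:resp}
m'=-\tfrac12\sT_\tau\sT_\tau^*\sigma',
\end{equation}
and the $\sigma$-derivative of \eqref{eq:fix} is $1+\frac12w\sT_\tau\sT_\tau^*$. This is invertible on $Y$ if and only if $1+\frac12\sT_\tau^*w\sT_\tau$ is invertible on $e^{-\beta t}L^2$. On $L^2$, the latter is the operator of $\frac12\Q$, and by Lemma~\ref{lem:coer} its inverse is bounded uniformly in $\tau$. By \eqref{eq:T}, conjugation with $e^{\beta t}$ changes it by $O(\beta)$. So we have invertibility for a small $\beta$ independent of $\tau$ and $s$.

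The pairs $(\sigma^\tau,\rho_\tau)$ form a compact graph over $\Gamma$. Indeed, if $\rho_\tau=\rho_{\tau'}$ with $\tau<\tau'$, then minimality forces the action between these times to vanish, and hence $\rho_t=\rho_+$ for all $t\geq\tau$. The implicit function theorem now gives a smooth solution $\sigma(\mu)$ of \eqref{eq:fix} near $\Gamma$, which is the only solution near this graph. Set $\Phi_t\mu=m_t$. Uniqueness shows that the constructions for different $s$ agree, and that $\sigma(\Phi_t\mu)=\sigma(\mu)_{t+\cdot}$. In particular, $\Phi_t$ is a semiflow.

Define
\[
F(\mu)=-\ip{\log\hat u_0}\mu-\frac12\int_0^\infty\ip{\sigma_t}{m_t+\rho_+}dt.
\]
Under a variation of $\mu$, the second term varies by $-\int\ip{\sigma'}mdt$, by \eqref{eq:fix}. Since $\frac d{dt}\ip{\hat u'}{\hat v}=\ip{\sigma'}m$, we also have $-\ip{\hat u_0'/\hat u_0}\mu=\int\ip{\sigma'}mdt$. These contributions cancel, so $\delta F(\mu)=-\log\hat u_0$, and (i) follows. Differentiating $(m,\log\hat u)$ in $\mu$ at $\rho_\tau$ produces the Jacobi fields, which gives (iii). Finally, we differentiate
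\[
F(m_t)=-\ip{\log\hat u_t}{m_t}-\frac12\int_t^\infty\ip{\sigma_{t'}}{m_{t'}+\rho_+}dt'
\]
at $t=0$ to find $\ip{\partial_t\log\hat u}\mu=\frac12\ip{w\mu}\mu-\frac12\ip{w\rho_+}{\rho_+}$. As $\partial_t\hat u=h[\mu]\hat u$ at $t=0$, this is \eqref{eq:HJ}.
\end{proof}

Let $m$ be a curve in $\PP$ which stays near $\Gamma$, and let $\alpha$ be optimal in the definition of $I$. By \eqref{eq:HJ},
\[
I_{[0,t]}[m]+F(m_t)-F(m_0)=\frac14\int_0^t\!\!\int|\alpha+2\nabla\delta F(m)|^2dm\,dt'.
\]
Suppose that $m_\infty=\rho_+$. Letting $t\to\infty$ through good times and using (P3), we obtain
\begin{equation}\label{eq:ver}
J[m]\geq F(m_0),\quad\text{with equality if and only if }m_t=\Phi_tm_0.
\end{equation}
In particular, for $\mu\in\PP$ near $\Gamma$ of finite entropy,
\begin{equation}\label{eq:FEnt}
F(\mu)+\tfrac12\Ent\mu=\A[(\Phi_t\mu)_{t\geq0}],
\end{equation}
which is positive unless $\mu=\rho_+$.

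\begin{proof}[Proof of Proposition~\ref{prop:inst}]
Linear interpolation shows that $S<\infty$, and (P4) shows that $S>0$. Fix $0<r_0<\|\rho_+-\rho_-\|$. Take a minimizing sequence $m^k$, translated so that $0$ is the first time at which $\|m_t^k-\rho_-\|=r_0$. By (P1), a subsequence converges locally uniformly to a curve $m$ with
\[
\A[m]\leq S,\qquad m_{-\infty}=\rho_-,\qquad a:=\A_{(-\infty,0]}[m]>0.
\]
Suppose that $m_{+\infty}=\rho_-$. Choose good times $t_k\in[T,T+1]$, and replace $m^k$ before $t_k$ by the time reversal of $R\Phi_tRm^k_{t_k}$. By \eqref{eq:FEnt} and (P3), the new piece has action less than $a/2$ when $T$, and then $k$, is large. This contradicts the definition of $S$. So $m$ is an instanton.

Now let $m$ be any instanton. By \eqref{eq:ver}, it follows $\Phi$ after some time $t_1$. There it has the form $uv$, with the stated convergence because $w$ is smoothing. Extend $u$ to all earlier times by solving $\partial_tu=h[m_t]u$ backward. For $t_0<t_1$, \eqref{eq:FEnt} and (P2) show that $m$ minimizes $I_{[t_0,t_1]}[\tilde m]+F(\tilde m_{t_1})$ among nearby curves $\tilde m$ with $\tilde m_{t_0}=m_{t_0}$. Computing $\frac d{dt}\ip{\log u}{\tilde m}$, we find that the cost of $\tilde m$ with drift $\tilde\alpha$ is
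\[
\text{const}+\frac14\int_{t_0}^{t_1}\!\!\int|\tilde\alpha-2\nabla\log u|^2d\tilde m\,dt+O\Bigl(\sup_t\|\tilde m_t-m_t\|^2\Bigr).
\]
The middle term is convex in $(\tilde m,\tilde\alpha\tilde m)$, and it vanishes for the curve with drift $2\nabla\log u$. Taking convex combinations with this curve, we see that the term must vanish for $m$. Since $t_0$ is arbitrary, $m$ is smooth and positive, and $(u,m/u)$ solves \eqref{eq:sys} on $\R$.

A smooth positive curve has only one gradient drift, so $m$ determines $u$ up to a constant factor. Applying the result to $Rm_{-t}$ therefore gives the behavior at $-\infty$.
\end{proof}

From now on we are in the instanton case.

\begin{lemma}\label{lem:M}
We have $M_\infty>0$, $M_0\geq0$, $z\neq0$, and $\ker M_0=\R z$.
\end{lemma}

\begin{proof}
Since $\dot\rho_t=D\Phi_t(\rho_0)\dot\rho_0$ for $t\geq0$ and $\rho_0\neq\rho_+$, we have $z\neq0$. Both operators are the identity plus a smoothing operator, so it suffices to test them on smooth functions.

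Let $n_0$ be smooth and of mean zero. It extends to a Jacobi field on $[0,\infty)$ with $\theta_0=-Q_0n_0$ modulo constants. The symmetry $(u,v)(t)\mapsto(Rv,Ru)(-t)$ of \eqref{eq:sys} acts on Jacobi fields by
\[
(n,\theta)(t)\mapsto\bigl(Rn,R(n/\rho-\theta)\bigr)(-t).
\]
So $n_0$ also extends to a unique Jacobi field on $(-\infty,0]$, with $\theta_0=n_0/\rho_0+RQ_0Rn_0$ modulo constants. Let $\xi=\sqrt\rho\,\nabla\theta$ on each half-line. Then $\sT\xi=n$, and \eqref{eq:Green} gives
\[
\Q(\xi)=\ip{n_0/\sqrt{\rho_0}}{M_0\,(n_0/\sqrt{\rho_0})}.
\]
By (H2), this is nonnegative and vanishes exactly when $\xi\in\R\xi^0$, that is, when $n_0\in\R\dot\rho_0$. The same computation for the stationary solution, with $R$ omitted from the symmetry, expresses $M_\infty$ through $\Q_\infty$.
\end{proof}

\subsection{Step 3: The corrections}
Fix $p\geq1$. With $F_0=F$, we look for
\[
\Psi_N(\ux)=e^{-NF^N(\mu_{\ux})},\qquad F^N=\sum_{j=0}^pN^{-j}F_j,\qquad \tilde E_N=Ne+\sum_{j=1}^pN^{1-j}e_j.
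\]
By \eqref{eq:chain},
\[
\Psi_N^{-1}H_N\Psi_N=N\Bigl(\W(\mu_{\ux})+\ip{\Delta\delta F^N-|\nabla\delta F^N|^2}{\mu_{\ux}}\Bigr)+\Lambda F^N(\mu_{\ux}).
\]
The term of order $N$ is $Ne$, by \eqref{eq:HJ}. By \eqref{eq:flow}, the coefficient of $N^{1-j}$ is
\[
\frac d{dt}\Big|_{t=0}F_j(\Phi_t\mu)+f_j(\mu),\qquad f_j(\mu)=\Lambda F_{j-1}(\mu)-\sum_{0<i<j}\ip{\nabla\delta F_i\cdot\nabla\delta F_{j-i}}\mu.
\]
We make it equal to $e_j$ by defining recursively
\[
e_j=f_j(\rho_+),\qquad F_j(\mu)=\int_0^\infty\bigl(f_j(\Phi_t\mu)-f_j(\rho_+)\bigr)dt.
\]
By Proposition~\ref{prop:F}(i), the integrand and its derivatives decay exponentially, so $F_j$ is smooth near $\Gamma$. Thus, uniformly on a neighborhood of $\Gamma$ in $\PP$,
\begin{equation}\label{eq:WKB}
H_N\Psi_N=(\tilde E_N+\epsilon_N)\Psi_N,\qquad\epsilon_N=O(N^{-p}).
\end{equation}
Note that
\begin{equation}\label{eq:F1}
F_1(\rho_+)=0,\qquad F_1(\rho_0)=\int_0^\infty(\gamma_t-\gamma_\infty)dt.
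\end{equation}
By \eqref{eq:FEnt} and Lemmas~\ref{lem:Lap} and~\ref{lem:M}, for every small closed neighborhood $O$ of $\rho_+$,
\begin{equation}\label{eq:norm}
\int_{\mu_{\ux}\in O}\Psi_N^2\,d\ux\longrightarrow(\det M_\infty)^{-1/2}.
\end{equation}

\section{The correspondence: eigenfunctions and the WKB state}\label{sec:cor}
\subsection{Optimality of the phase}
We first remove from \eqref{eq:ver} the requirement that the curve stay near $\Gamma$.

\begin{lemma}\label{lem:opt}
We have $J[m]\geq F(m_0)$ if $m_0$ is sufficiently close to $\Gamma$ and $m_\infty=\rho_+$. If $m_0$ is sufficiently close to $\rho_+$, then this holds without the condition on $m_\infty$.
\end{lemma}

\begin{proof}
Otherwise, there are curves $m^k$ with $J[m^k]<F(m_0^k)$ and $m_0^k\to\rho_\tau$, where either $m^k_\infty=\rho_+$ for all $k$, or $\tau=\infty$. By (P2), $J\geq\frac12I_{[0,1]}+\A_{[1,\infty)}-C$. So a subsequence converges locally uniformly to a curve $m$.

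Set $a_\tau=\A_{[\tau,\infty)}[\rho]\leq S/2$. By \eqref{eq:FEnt}, $F(\rho_\tau)=a_\tau-\frac12\Ent\rho_\tau$. We evaluate $J[m^k]$ at good times in $[1,2]$ and use (P1)--(P3) to obtain
\begin{equation}\label{eq:tail}
\A_{[0,T]}[m]+\limsup_{k\to\infty}\A_{[T,\infty)}[m^k]\leq a_\tau,\qquad T>2.
\end{equation}
On the other hand, $\A[m]\geq a_\tau$. This is trivial for $\tau=\infty$. If $\tau<\infty$ and $m_\infty=\rho_+$, it follows by joining $\rho|_{(-\infty,\tau]}$ to $m$. If $m_\infty=\rho_-$, joining the reversal of $m$ to $\rho|_{[\tau,\infty)}$ gives $\A[m]\geq S-a_\tau\geq a_\tau$.

Hence $\A[m]=a_\tau$, and the second term in \eqref{eq:tail} tends to zero as $T\to\infty$. By (P4), $m^k\to m$ uniformly on $[0,\infty)$, and $m^k_\infty=m_\infty$ for large $k$. If $\tau=\infty$, then $m\equiv\rho_+$. If $\tau<\infty$, then $m_\infty=\rho_+$, and the uniqueness of the instanton gives $m_t=\rho_{\tau+t}$. In both cases, $m^k$ stays near $\Gamma$ and tends to $\rho_+$, contradicting \eqref{eq:ver}.
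\end{proof}

\subsection{From subexponential bounds to asymptotics}
The next proposition is the central step of the paper.

\begin{prop}\label{prop:key}
There is an order $p$ with the following property. Let $\Gamma'$ be $\Gamma$ or $\{\rho_+\}$, and let $O$ be a sufficiently small closed neighborhood of $\Gamma'$ in $\PP$. Then there are a closed ball $\B$ about $\rho_+$ and a neighborhood $O'$ of $\Gamma'$, with $\B\subset O'\subset O$, such that the following holds.

Suppose that $\psi$ is a real solution of $H_N\psi=E\psi$ on $O$, with $E\leq\tilde E_N+CN^{-p}$, and that $r=\psi/\Psi_N$ satisfies
\begin{equation}\label{eq:apriori}
\max_O|r|\leq e^{o(N)}\varkappa_N,\qquad\varkappa_N:=\max_\B|r|>0.
\end{equation}
Then, for one choice of sign, $r=\pm\varkappa_N(1+O(N^{-4}))$ uniformly on $O'$.
\end{prop}

\begin{proof}
Consider the diffusion with generator $L=\Delta+2\nabla\log\Psi_N\cdot\nabla$, namely
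\[
dx_j=-2\nabla\delta F^N(\mu_{\ux})(x_j)dt+\sqrt2\,dB_j,
\]
stopped when its empirical measure $\mu_t$ leaves the interior of $O$. We organize the argument into three steps.

\medskip\noindent\textbf{Step I: Confinement.} By It\^o's formula,
\[
d\mu=\bigl(\Delta\mu+2\dv(\mu\nabla\delta F^N(\mu))\bigr)dt+dZ,
\]
where $Z$ is a continuous martingale in $H^{2-s_0}$ with quadratic variation at most $Ct/N$. Let $Z_T^*$ be the maximum of its norm on $[0,T]$. Then $\mathbb E(Z_T^*)^2\leq C_T/N$, and $\mathbb P(Z_T^*>\varepsilon)\leq Ce^{-c_T\varepsilon^2N}$ by the dimension-free martingale bounds of \cite{KS}.

The stochastic convolution equals $Z_t+\int_0^t\Delta e^{(t-t')\Delta}Z_{t'}dt'$. Moreover, $\mu\mapsto\mu\nabla\delta F(\mu)$ is Lipschitz on $O$ for $\|\cdot\|$. Duhamel's formula and Gronwall's inequality with kernel $(t-t')^{-1/2}$ therefore give, up to the stopping time and as long as $\Phi_t\mu_0\in O$,
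\begin{equation}\label{eq:track}
\|\mu_t-\Phi_t\mu_0\|\leq C_T\bigl(Z_T^*+O(1/N)\bigr),\qquad t\leq T.
\end{equation}

By Proposition~\ref{prop:F}(i), $\|\Phi_t\mu-\rho_+\|\leq Ce^{-\beta t}\|\mu-\rho_+\|$ near $\rho_+$. Fix $T_0$ with $Ce^{-\beta T_0}\leq\frac12$. Choose $\B$ and $O'\supset\B$ so that the orbits of $\Phi$ from $O'$ stay in a compact subset of the interior of $O$ and converge uniformly to $\rho_+$. Let $t_N=T_0\lceil C_1\log N\rceil$, with $C_1$ large. Let $\mathcal G$ be the event that the process is not stopped by time $2t_N$ and that $\mu_{2t_N}\in\B$. We apply \eqref{eq:track} first on a fixed interval, and then on successive intervals of length $T_0$. This gives
\begin{equation}\label{eq:good}
\mathbb P_{\ux}(\mathcal G)\geq1-e^{-cN},\qquad\mu_{\ux}\in O'.
\end{equation}

\medskip\noindent\textbf{Step II: A Doeblin bound.} We claim that for large $N$,
\begin{equation}\label{eq:Doeb}
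\mathbb P_{\ux}(\mathcal G,\ \ux(2t_N)\in D)\geq N^{-C_0}\qquad\text{if }\mu_{\ux}\in\B\text{ and }\rho_+^{\otimes N}(D)\geq\tfrac12,
\end{equation}
where $C_0$ does not depend on $p$ or $O$.

Let $d_k$ be the $L^2(\mathbb P_{\ux})$ norm of $\|\mu_{kT_0}-\rho_+\|$, restricted to the event that the process has not stopped and that $\mu_{iT_0}\in\B$ for all $i<k$. By \eqref{eq:track}, $d_{k+1}\leq\frac12d_k+CN^{-1/2}$. So with probability at least $\frac12$, the process reaches at time $t_N$ a configuration $\underline y$ with $\|\mu_{\underline y}-\rho_+\|\leq CN^{-1/2}$.

Let $\mathbb P^0$ be the law of $N$ \emph{independent} diffusions with drift $\nabla\log\rho_+=-2\nabla\delta F(\rho_+)$, started from such a $\underline y$. Under $\mathbb P^0$, the mean of $\mu_t-\rho_+$ evolves by a bounded semigroup, and its variance is at most $C/N$. Hence $\mathbb E^0\|\mu_t-\rho_+\|^2\leq C/N$ for all $t$. As in Step I, this process stays in the interior of $O$ until time $t_N$ with probability $1-o(1)$. Its density at time $t_N$ with respect to $\rho_+^{\otimes N}$ is $(1+O(e^{-ct_N}))^N=1+o(1)$, provided that $C_1$ is large. Therefore the event $\mathcal D$ that the process is not stopped and lies in $D$ at time $t_N$ satisfies $\mathbb P^0(\mathcal D)\geq\frac13$.

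For each particle, the two drifts differ by at most $C\|\mu_t-\rho_+\|+O(1/N)$. By Girsanov's theorem, the relative entropy of the stopped laws obeys
\[
H(\mathbb P^0|\mathbb P_{\underline y})\leq CN\int_0^{t_N}\Bigl(\mathbb E^0\|\mu_t-\rho_+\|^2+O(N^{-2})\Bigr)dt\leq C\log N.
\]
The entropy inequality
\[
\mathbb P^0(\mathcal D)\log\frac1{\mathbb P_{\underline y}(\mathcal D)}\leq H(\mathbb P^0|\mathbb P_{\underline y})+\log2
\]
now gives $\mathbb P_{\underline y}(\mathcal D)\geq N^{-C}$. The Markov property and \eqref{eq:good} yield \eqref{eq:Doeb}. The choices of $p$ and $O$ enter only through the terms $O(1/N)$ and the rate in \eqref{eq:good}. So they affect how large $N$ must be, but not $C_0$. We fix an integer $p\geq C_0+5$.

\medskip\noindent\textbf{Step III: Oscillation.} By \eqref{eq:WKB}, $Lr=(\tilde E_N+\epsilon_N-E)r$. Let $\zeta$ be the minimum of $2t_N$ and the stopping time. Then
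\[
r(\ux)=\mathbb E_{\ux}\Bigl[e^{\int_0^\zeta(E-\tilde E_N-\epsilon_N)dt}\,r(\ux(\zeta))\Bigr].
\]
The weight is at most $1+O(t_NN^{-p})$. By \eqref{eq:apriori} and \eqref{eq:good}, the complement of $\mathcal G$ contributes at most $e^{-cN}\varkappa_N$. Hence, on $O'$,
\begin{equation}\label{eq:mean}
r(\ux)=\omega_N\,\mathbb E_{\ux}[r(\ux(2t_N));\mathcal G]+O(\varkappa_Nt_NN^{-p}),\qquad\omega_N=e^{2t_N(E-\tilde E_N)}.
\end{equation}
Evaluating at a maximum of $|r|$ on $\B$ gives $\omega_N\geq1-O(t_NN^{-p})$. So we may replace $\omega_N$ by $1$ in \eqref{eq:mean}.

Let $r^+$ and $r^-$ be the maximum and minimum of $r$ on $\B$. One of the sets $\{2r\leq r^++r^-\}$ and $\{2r\geq r^++r^-\}$ has $\rho_+^{\otimes N}$-measure at least $\frac12$. In the first case we evaluate \eqref{eq:mean} at the maximum point, and in the second at the minimum point. By \eqref{eq:Doeb}, either way
\[
\tfrac12N^{-C_0}(r^+-r^-)\leq C\varkappa_Nt_NN^{-p}.
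\]
Thus $r^+-r^-=O(\varkappa_NN^{-4})$. Using \eqref{eq:mean} once more extends the conclusion from $\B$ to $O'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:WKB}}\label{ssec:WKB}
We treat at the same time a single well eigenfunction, which is needed in the next section. Let $\Theta\geq0$ be a smooth function of $\|\mu-\rho_-\|^2$, with $\Theta(\rho_-)>0$ and with support in a small neighborhood of $\rho_-$. Let $\psi_+>0$ be the normalized ground state of $H_N+N\Theta(\mu_{\ux})$, and let $E_+$ be its energy. The neighborhoods in Lemma~\ref{lem:opt} and Proposition~\ref{prop:key} do not depend on $\Theta$. We take the support of $\Theta$ to be disjoint from them.

Let $\chi$ be a Lipschitz cutoff on $\PP$, supported near $\rho_+$ and equal to $1$ on a smaller neighborhood. By \eqref{eq:WKB},
\[
\ip{\chi\Psi_N}{(H_N-\tilde E_N)\chi\Psi_N}=\int\bigl(\epsilon_N\chi^2+|\nabla_{\ux}\chi|^2\bigr)\Psi_N^2\,d\ux.
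\]
The gradient term is exponentially small by \eqref{eq:FEnt} and \eqref{eq:Sanov}. The function $\chi\Psi_N$ and its reflection have disjoint supports, so \eqref{eq:norm} and the min-max principle give
\begin{equation}\label{eq:upper}
E_0,E_1,E_+\leq\tilde E_N+CN^{-p}.
\end{equation}

Let $\psi$ be one of $\psi_0,\psi_1,\psi_+$. Set $G_N(\mu_{\ux})=-N^{-1}\log|\psi(\ux)|$, and $G_N=\infty$ on the rest of $\PP$. Normalization and the heat kernel bound give $1\leq\max|\psi|\leq e^{CN}$. It suffices to prove Theorems~\ref{thm:split} and~\ref{thm:WKB} along a subsequence of any given sequence. We may therefore assume, for all three eigenfunctions, that $G_N$ converges in the sense of De Giorgi to a lower semicontinuous $G$. This means that $\liminf G_N(\mu_N)\geq G(\mu)$ whenever $\mu_N\to\mu$, with convergence for some such sequence. The function $G$ is bounded below, and $\min G\leq0$.

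Suppose that $G(\mu)<\infty$. The Feynman--Kac formula, \eqref{eq:upper}, and \eqref{eq:DG} show that $G(\mu)$ is at least the right-hand side of \eqref{eq:DG}, where $\Theta$ is omitted for $\psi_0,\psi_1$. Iterating, we find a curve $m$ starting at $\mu$ with
\[
G(\mu)\geq I_{[0,k]}[m]+\int_0^k\Theta(m_t)dt+G(m_k),\qquad k\in\mathbb N.
\]
By (P2) and (P4), $m$ converges to $\rho_+$ or $\rho_-$. For $\psi_+$ the limit must be $\rho_+$, since $\Theta(\rho_-)>0$. For $\psi_0,\psi_1$, parity gives $G(\rho_-)=G(\rho_+)$. Letting $k\to\infty$, we obtain in all cases
\begin{equation}\label{eq:G}
G(\mu)\geq J[m]+g,\qquad g:=G(\rho_+)-F(\rho_+)\in\R.
\end{equation}

By Lemma~\ref{lem:opt}, $G\geq F+g$ near $\Gamma$ in the case of $\psi_+$, and near $\rho_+$ in the case of $\psi_0,\psi_1$. Equality holds at $\rho_+$. This gives \eqref{eq:apriori}, with $\varkappa_N=e^{-Ng+o(N)}$. So Proposition~\ref{prop:key} applies.

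It remains to determine $\varkappa_N$. By \eqref{eq:G} and (P4), $2G+\Ent\geq2g+c$ outside any given neighborhood of $\rho_+$ (for $\psi_+$) or of $\{\rho_\pm\}$ (for $\psi_0,\psi_1$). By \eqref{eq:Sanov}, the mass of $\psi^2$ there is $o(\varkappa_N^2)$. Hence \eqref{eq:norm} shows that $\varkappa_N^2$ tends to $(\det M_\infty)^{1/2}$ for $\psi_+$, and to half of this for $\psi_0,\psi_1$. In particular, $g=0$. We have proved the asymptotics in Theorem~\ref{thm:WKB}, together with
\begin{equation}\label{eq:psi+}
\psi_+=\varkappa_N\bigl(1+O(N^{-4})\bigr)\Psi_N\quad\text{near }\Gamma,\qquad\varkappa_N^2\to(\det M_\infty)^{1/2},
\end{equation}
and
\begin{equation}\label{eq:overlap}
\ip{\psi_j}{\psi_+}\to2^{-1/2},\qquad j=0,1.
\end{equation}
The ground state $\psi_0$ is positive, hence even. If $\psi_1$ were even along a subsequence, we would obtain $\ip{\psi_0}{\psi_1}\to1$. So $\psi_1$ is odd for large $N$. \qed

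\section{The splitting: the flux through the instanton}\label{sec:split}
\subsection{Reduction to a flux}
Let $\psi_-=\psi_+\circ R$ and
\[
K_N=N\int\Theta(\mu_{\ux})\psi_+\psi_-\,d\ux>0.
\]
The eigenvalue equations give the exact identities
\[
(E_+-E_j)\ip{\psi_j}{\psi_+}=N\int\Theta(\mu_{\ux})\psi_+\psi_j\,d\ux,\qquad j=0,1.
\]
If the support of $\Theta$ is small enough, then Theorem~\ref{thm:WKB} and \eqref{eq:psi+} show that $\psi_j=((-1)^j2^{-1/2}+o(1))\psi_-$ uniformly on it. By \eqref{eq:overlap}, $E_+-E_j=((-1)^j+o(1))K_N$. Therefore
\begin{equation}\label{eq:2K}
E_1-E_0=(2+o(1))K_N.
\end{equation}

We move this integral to the middle of the instanton. If $t\leq0\leq t'$ and $t\neq t'$, then $\rho_t\neq\rho_{t'}$, since otherwise removing the loop would lower the action. So there is a Lipschitz function $\ell$ on $\PP$ with the following properties: $\ell(\rho_t)$ has the sign of $t$; $\ell=\pm1$ near $\rho_\pm$; and near $\rho_0$,
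\[
\ell(\mu)=\|z\|_{L^2}^{-1}\ip{\dot\rho_0/\rho_0}\mu.
\]
We may assume that $\ell=-1$ on the support of $\Theta$, and that $\ell=1$ on its reflection. Now
\[
\dv(\psi_-\nabla\psi_+-\psi_+\nabla\psi_-)=N(\Theta-\Theta\circ R)\psi_+\psi_-.
\]
We integrate this against the standard normal distribution function evaluated at $\sqrt N\ell(\mu_{\ux})$, and obtain
\begin{equation}\label{eq:flux}
(1+o(1))K_N=\sqrt{\frac N{2\pi}}\int e^{-N\ell^2/2}\,\psi_+\psi_-\,q_N\,d\ux,\qquad q_N=\nabla_{\ux}\ell\cdot\nabla_{\ux}\log\frac{\psi_+}{\psi_-}.
\end{equation}

\begin{lemma}\label{lem:q}
The functions $q_N$ are uniformly bounded. Near $\rho_0$, we have $q_N=q(\mu_{\ux})+O(1/N)$, where $q$ is continuous and $q(\rho_0)=\|z\|_{L^2}$.
\end{lemma}

\begin{proof}
The function $f=\log\psi_+$ solves $\Delta f+|\nabla f|^2=U_N$, where $U_N=N(\W+\Theta)-E_+$ satisfies $|U_N|\leq CN$ and $|\nabla U_N|\leq C\sqrt N$. We use Bernstein's method. At a maximum of $|\nabla f|^2$, we have $|D^2f|^2\leq|\nabla f||\nabla U_N|$, and so
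\[
(U_N-|\nabla f|^2)^2=(\Delta f)^2\leq dN|D^2f|^2\leq CN^{3/2}|\nabla f|.
\]
Hence $|\nabla f|\leq C\sqrt N$ and $|\Delta f|\leq CN$ everywhere. Since $|\nabla_{\ux}\ell|\leq CN^{-1/2}$, the first claim follows.

Next, let $f_1=\log(\psi_+/(\varkappa_N\Psi_N))$. Near $\rho_0$, we have $|\Delta f_1|\leq CN$, and $|f_1|\leq CN^{-4}$ by \eqref{eq:psi+}. At the center of a cube of side $2a$ in $\R^{dN}$, each partial derivative of $f_1$ is bounded by
\[
\frac{dN}a\sup|f_1|+\frac a2\sup|\Delta f_1|;
\]
see \cite[\S3.4]{GT}. Taking $a=N^{-2}$ gives $\nabla_{x_j}f_1=O(1/N)$. By \eqref{eq:chain}, the second claim holds with
\[
q(\mu)=\ip{\nabla\delta\ell\cdot\nabla\delta(F\circ R-F)}\mu.
\]
Since $Ru_0$ is a multiple of $v_0$, Proposition~\ref{prop:F}(iii) gives $\nabla\delta(F\circ R-F)(\rho_0)=\nabla\log(u_0/v_0)$. By \eqref{eq:sys}, $\dot\rho=-\dv(\rho\nabla\log(u/v))$. Thus $q(\rho_0)=\ip{\delta\ell}{\dot\rho_0}=\|z\|_{L^2}$.
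\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}
Let $G$ be the function associated to $\psi_+$ in Section~\ref{ssec:WKB}. By \eqref{eq:G} with $g=0$, the quantity $G(\mu)+G(R\mu)+\Ent\mu$, when finite, is at least the action of some curve from $\rho_-$ to $\rho_+$ through $\mu$. So it is at least $S$, and by (H2) equality is possible only on the instanton. On the instanton, $\ell$ vanishes only at $\rho_0$. Hence the lower semicontinuous function
\[
G+G\circ R+\tfrac12\ell^2+\Ent
\]
exceeds $S$ everywhere except possibly at $\rho_0$. By \eqref{eq:Sanov} and Lemma~\ref{lem:q}, the complement of any neighborhood of $\rho_0$ contributes $O(e^{-N(S+c)})$ to \eqref{eq:flux}.

Near $\rho_0$, we use \eqref{eq:psi+} for both $\psi_+$ and $\psi_-$, which is allowed because $R\rho_0=\rho_0$. We then apply Lemma~\ref{lem:Lap} with
\[
U=F+F\circ R+\tfrac12\ell^2,\qquad a=q\,e^{-F_1-F_1\circ R}.
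\]
By \eqref{eq:FEnt} and the argument just given, $U+\Ent$ has the unique minimizer $\rho_0$, where its value is $S$. The operator $M$ of that lemma is $M_0$ plus the orthogonal projection onto $\R z$. By Lemma~\ref{lem:M}, it is positive and its determinant is $\det'M_0$. Therefore
\[
K_N=(1+o(1))\sqrt{\frac N{2\pi}}\,(\det M_\infty)^{1/2}\,\|z\|_{L^2}\,e^{-2F_1(\rho_0)}\,({\det}'M_0)^{-1/2}\,e^{-NS}.
\]
Together with \eqref{eq:F1} and \eqref{eq:2K}, this proves the theorem. \qed

\subsection{An example: atoms in a cavity}\label{ssec:ex}
We close with the proof of Theorem~\ref{thm:cav}.

\medskip\noindent\textbf{Step I: The minimizers.} Let $\lambda(b)$ and $\phi_b$ be the ground state energy and ground state of $-\partial_x^2-b\cos x$. Since $-\kappa y^2/2=\min_b(b^2/(2\kappa)-by)$, the minimizers of $\E$ are the densities $\phi_b^2$ for which $b$ minimizes $\lambda(b)+b^2/(2\kappa)$. The critical points solve $b=\kappa\mathfrak m(b)$, where $\mathfrak m(b)=\ip\cos{\phi_b^2}$. The function $\mathfrak m$ is odd and tends to $1$ at $+\infty$. Moreover,
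\begin{equation}\label{eq:susc}
\mathfrak m'(b)=2\ip{\eta_b}{(-\partial_x^2-b\cos x-\lambda(b))^{-1}\eta_b}>0,\qquad\eta_b=(\cos x-\mathfrak m(b))\phi_b.
\end{equation}
By the harmonic approximation, the spectral gap is at least $c\sqrt b$ for large $b$. Using this both for the resolvent and in the Poincar\'e inequality for $\|\eta_b\|_{L^2}$, we find that $b\,\mathfrak m'(b)\leq C\ip{\sin^2}{\phi_b^2}\to0$.

So $\mathfrak m(b)/b$ has negative derivative for large $b$, and it has a positive lower bound on each interval $(0,b_0]$. For large $\kappa$, there is therefore exactly one positive critical point $b_*$. It satisfies $\kappa\mathfrak m'(b_*)<1$, and $\kappa\mathfrak m(b)-b$ has the sign of $b_*-b$ for $b>0$. The minimizers are $\phi_{\pm b_*}^2$. By \eqref{eq:susc} and the Cauchy--Schwarz inequality, $\kappa\mathfrak m'(b_*)<1$ gives (H1).

\medskip\noindent\textbf{Step II: A scalar equation.} Let $b:\R\to\R$ be bounded and continuous. The unit time propagators of $-\partial_x^2-b(t)\cos x$ have kernels bounded above and below. By Birkhoff's contraction theorem \cite{Birkhoff}, the backward and forward equations have positive solutions $u,v$ on $\R$, unique up to constant factors. These are limits of solutions on finite intervals, and the influence of distant times is exponentially small. By uniqueness, they are even in $x$.

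Let $X$ be the diffusion with drift $2\partial_x\log u$ and marginals proportional to $uv$, and set $\mathfrak M[b](t)=\mathbb E\cos X_t$. Differentiating the Feynman--Kac formula, we see that the derivative of $\mathfrak M$ has the kernel
\[
c_b(t,t')=\operatorname{Cov}(\cos X_t,\cos X_{t'})=O(e^{-c|t-t'|}).
\]
This kernel is continuous under bounded, locally uniform convergence of $b$. It is also positive. Indeed, for $t<t'$, the function $x\mapsto\mathbb E[\cos X_{t'}|X_t=x]$ is even. Its derivative solves a parabolic equation on $(0,\pi)$ with zero boundary values, and so it is negative there. Two strictly decreasing functions of $|X_t|\in[0,\pi]$ are positively correlated.

By Proposition~\ref{prop:inst}, an instanton is determined by $b(t)=\kappa\ip\cos{\rho_t}$, which satisfies
\begin{equation}\label{eq:front}
b=\kappa\mathfrak M[b],\qquad b(\pm\infty)=\pm b_*.
\end{equation}
Monotonicity of $\mathfrak M$ gives $\sup b\leq\kappa\mathfrak m(\sup b)$, so $b\leq b_*$. Likewise $b\geq-b_*$. Both inequalities are strict because $c_b>0$.

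\medskip\noindent\textbf{Step III: Uniqueness.} We use the sliding method \cite{BN}. Let $b,\tilde b$ solve \eqref{eq:front}, and set $D_a=b(\cdot+a)-\tilde b$. Then $D_a$ vanishes at infinity, and
\[
D_a(t)=\kappa\int\bar c_a(t,t')D_a(t')dt',
\]
where $\bar c_a>0$ is the average of the kernels along the segment from $\tilde b$ to $b(\cdot+a)$. For the constant fields $\pm b_*$, we have $\kappa\int c_{\pm b_*}(t,t')dt'=\kappa\mathfrak m'(b_*)<1$. So there is $T$ such that $\kappa\int\bar c_a(t,t')dt'<1$ whenever $t$ and $t+a$ are both greater than $T$, or both less than $-T$. A negative global minimum of $D_a$ cannot occur at such a $t$. It must therefore lie in the compact interval $I_a$ of the remaining times.

For large $a$, we have $D_a>0$ on $I_a=[-T-a,T]$. To see this, split the interval at $-a/2$ and use $\inf_{t\geq-T}b>-b_*$ and $\sup_{t\leq T}\tilde b<b_*$. Thus $D_a\geq0$ for large $a$. Let $a_0$ be the smallest number such that $D_a\geq0$ for all $a\geq a_0$. It is finite, since $D_a(0)<0$ for very negative $a$.

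If $D_{a_0}\not\equiv0$, then $D_{a_0}>0$ everywhere. For $a$ near $a_0$, we would then have $D_a>0$ on $I_a$, and hence $D_a\geq0$. This contradicts the choice of $a_0$. So $\tilde b=b(\cdot+a_0)$, which proves uniqueness. Taking $\tilde b=b$ gives $a_0=0$, so $b$ is nondecreasing.

\medskip\noindent\textbf{Step IV: Nondegeneracy.} Differentiating \eqref{eq:front} gives $\dot b=\kappa c_b\dot b$, so $\dot b>0$. For $y\in L^2(\R)$, it follows that
\[
\|y\|_{L^2}^2-\kappa\ip y{c_by}=\frac\kappa2\iint c_b(t,t')\dot b(t)\dot b(t')\Bigl(\frac{y(t)}{\dot b(t)}-\frac{y(t')}{\dot b(t')}\Bigr)^2dt\,dt'\geq0,
\]
with equality only for $y\in\R\dot b$. The computation \eqref{eq:resp} on the whole line gives $\ip y{c_by}=\frac12\|\sT^*(y\cos)\|_{L^2}^2$. Given $\xi$, set $y(t)=\ip\cos{(\sT\xi)_t}$. Then
\[
\|y\|_{L^2}^2=\ip{\sT^*(y\cos)}\xi\leq\sqrt{2/\kappa}\,\|y\|_{L^2}\|\xi\|_{L^2}.
\]
Hence $\Q(\xi)=2\|\xi\|_{L^2}^2-\kappa\|y\|_{L^2}^2\geq0$, and equality forces $\xi\in\R\,\sT^*(\dot b\cos)$. The null space of $\Q$ is thus at most one-dimensional, and it contains $\xi^0\neq0$. This proves (H2). \qed

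\end{document}
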